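\documentclass[12pt]{amsart}

\usepackage{amsthm,amssymb,amsmath,amsfonts}

\newcommand{\CC}{\ensuremath{\mathbb{C}}}
\newcommand{\QQ}{\ensuremath{\mathbb{Q}}}
\newcommand{\RR}{\ensuremath{\mathbb{R}}}
\newcommand{\Z}{\ensuremath{\mathbb{Z}}}
\newcommand{\CG}{\ensuremath{\mathfrak{C}}}
\newcommand{\ka}{\ensuremath{\Bbbk}}
\newcommand{\Pro}{\ensuremath{\mathbb{P}}}
\newcommand{\OO}{\ensuremath{\mathcal{O}}}
\newcommand{\Bir}{\ensuremath{\operatorname{Bir}}}
\newcommand{\Br}{\ensuremath{\operatorname{Br}}}
\newcommand{\simq}{\ensuremath{\sim_{\QQ}}}

\makeatletter
\@addtoreset{equation}{section}
\makeatother

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{definition}[equation]{Definition}

\theoremstyle{remark}
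\newtheorem{remark}[equation]{Remark}

\title{Unirational varieties without Calabi--Yau models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n \geqslant 3$ we construct a unirational complex variety of dimension $n$ which is not birational to any normal projective variety with pseudo-effective anticanonical class. In particular it is not birational to a Calabi--Yau pair, however singular. The variety is defined over $\QQ$ and is a quotient of a rational variety by a group of order $4$. In dimension $3$ it is an explicit conic bundle, all of whose double sections are surfaces of general type. We also construct surfaces with the same property over $\QQ$ and over every finite field of odd characteristic.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a subfield of finite index in $\CC(x_1, \ldots, x_n)$, for instance the field of invariants of a finite group of automorphisms. We study whether $K$ must have a projective model whose anticanonical class is effective.

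In geometric terms the question is as follows. A \textit{Calabi--Yau pair} is a normal projective variety $Y$ with an effective $\QQ$-divisor $D$ such that $K_Y + D$ is $\QQ$-Cartier and numerically trivial. We impose no condition on the singularities of the pair, so every variety of Fano type carries such a divisor. Is every unirational variety birational to a Calabi--Yau pair? Is this true at least for quotients of rational varieties by finite groups?

For $n \leqslant 2$ the answer is positive, because $K$ is purely transcendental by the theorems of L\"uroth and Castelnuovo. It is also positive for quotients of Fano varieties, since these are of Fano type.

For rationally connected varieties the answer is known. P.\,Cascini and Y.\,Gongyo asked whether each of them is birational to a variety of Fano type (see \cite[Question 5.2]{CG13}). I.\,Krylov \cite{Kr18} gave counterexamples in all dimensions $n \geqslant 3$. J.\,Koll\'ar observed that these examples are not birational to Calabi--Yau pairs either, and proved the following.

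\begin{theorem}[{\cite[Theorems 1 and 3]{Ko17}}]
\label{Kollar}
A general hypersurface of bidegree $(d, 2)$ in $\Pro^2_{\CC} \times \Pro^2_{\CC}$ with $d \geqslant 7$ is not birational to a Calabi--Yau pair. There are conic bundles over $\Pro^1_{\QQ}$ which are not birational over $\QQ$ to a Calabi--Yau pair.
\end{theorem}

As far as we know, none of the examples of \cite{Kr18} and \cite{Ko17} has been shown to be unirational. General conic bundles with a discriminant of large degree are in fact expected not to be unirational (see \cite{DJR26}). Anticanonical divisors are also a key tool in the proof of unirationality of conic bundles with at most $7$ singular fibres \cite{KM17}. One might therefore hope that the absence of a Calabi--Yau model is an obstruction to unirationality. We show that it is not. Our main results are these.

\begin{theorem}
\label{Main}
For every $n \geqslant 3$ there is a variety $X$ of dimension $n$ over $\QQ$ with the following properties.

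(i) The variety $X$ is birational over $\QQ$ to a quotient of a $\QQ$-rational variety by the group $\CG_2^2$. In particular, $X$ is unirational.

(ii) The variety $X_{\CC}$ is not birational to any normal projective variety with pseudo-effective anticanonical class. In particular, it is not birational to a Calabi--Yau pair.
\end{theorem}

For $n = 3$ one can take the affine hypersurface
$$
z^2 + P(s)Q(t)\,w^2 = \bigl(P(s) + Q(t)\bigr)\bigl((s + t)\,Q(t) + (s - t)\,P(s)\bigr),
$$
where $P$ and $Q$ are any polynomials of degree $28$ without multiple roots.

The theorem has a consequence for Cremona groups.

\begin{corollary}
\label{Cremona}
For every $n \geqslant 3$ there is a subgroup $G \cong \CG_2^2$ in $\Bir \Pro^n_{\CC}$ which cannot be regularized on any normal projective variety with pseudo-effective anticanonical class.
\end{corollary}

Over non-closed fields examples appear already in dimension $2$. The case of finite fields was left open in \cite[Example 21]{Ko17}, even without the requirement of unirationality.

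\begin{theorem}
\label{Surfaces}
Let $\ka$ be the field $\QQ$ or a finite field of odd characteristic. Then some quotient of a $\ka$-rational surface by $\CG_2^2$ is not birational over $\ka$ to any normal projective surface with pseudo-effective anticanonical class.
\end{theorem}

All our examples are conic bundles which acquire a section after a Galois base change with rational total space. Surfaces of this kind with arbitrarily many singular fibres were constructed by A.\,Trepalin \cite[Section 6]{Tr16}. Unirational conic bundles of higher dimension with a discriminant of large degree were constructed by A.\,Massarenti and M.\,Mella \cite{MM23}. A large discriminant alone does not exclude a Calabi--Yau model (see \cite[Examples 20 and 21]{Ko17}).

The proof of Theorem \ref{Main} has two ingredients. The first one is Theorem \ref{Criterion}: if a conic bundle with a large discriminant has a Calabi--Yau model, then it has a double section birational to a variety with pseudo-effective anticanonical class. The idea and the basic computation are due to Koll\'ar, who treats the bases $\Pro^1$ and $\Pro^2$ (see \cite[Lemma~9 and Theorem 13]{Ko17}). We allow the base to have any dimension and to change birationally.

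The second ingredient is the following statement.

\begin{theorem}
\label{Bisections}
Let $a_1, \ldots, a_N$ be distinct complex numbers and $b_1, \ldots, b_N$ be distinct complex numbers, where $N \geqslant 28$. Let $\alpha \in \Br \CC(s, t)$ be a class of order $2$ which has residue $t + a_i$ along each line $s = a_i$ and residue $s - b_j$ along each line $t = b_j$. Then every quadratic extension of $\CC(s, t)$ that splits $\alpha$ is the function field of a surface of general type.
\end{theorem}

The closest earlier result is due to J.\,Diller, L.\,Ji and E.\,Riedl \cite[Theorem 1.1]{DJR26}. They show that a standard conic bundle over $\Pro^2_{\CC}$ with a very general discriminant of degree at least $18$ has no rational double section. Like them, we control the singularities of a branch curve by means of the canonical resolution (cf. \cite[Proposition 3.1]{DJR26}). Their proof then uses hyperbolicity of the complement of a very general curve, which is not available for our discriminants. We use instead the Euler characteristic of the branch curve, computed along both rulings of $\Pro^1 \times \Pro^1$.

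The paper is organized in the following way.

Section 2 collects facts about anticanonical classes, residues and Mori conic bundles.

Section 3 describes the Mori fibre spaces birational to a conic bundle with a large discriminant.

Section 4 produces a double section from a pseudo-effective anticanonical class.

Section 5 deals with double covers of $\Pro^1 \times \Pro^1$ and contains the proof of Theorem \ref{Bisections}.

Section 6 gives the examples and the proofs of Theorem \ref{Main}, Corollary~\ref{Cremona} and Theorem \ref{Surfaces}.

Our notation is as follows.

\begin{itemize}

\item $\CG_2^2$ is the Klein four-group,

\item $K_X$ is the canonical class of a normal variety $X$,

\item $\simq$ is $\QQ$-linear equivalence,

\item $\kappa(D)$ is the Iitaka dimension of a divisor $D$,

\item $N_1(Z)$ is the real vector space of numerical classes of $1$-cycles on $Z$,

\item $e(X)$ is the topological Euler characteristic of $X$,

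\item $\partial_v \alpha$ is the residue of a Brauer class $\alpha$ at a discrete valuation $v$.

\end{itemize}

\section{Preliminaries}

Here we fix the terminology and recall what we need from the minimal model program, for which we refer to \cite{KM98} and \cite{BCHM}. In Sections 2--5 all varieties are defined over $\CC$ unless another field is named. Mori fibre spaces are projective, terminal and $\QQ$-factorial.

\begin{definition}
\label{Pseff}
Let $Y$ be a normal projective variety over any field and $A$ be an ample Cartier divisor on $Y$. A Weil $\QQ$-divisor $D$ is \textit{pseudo-effective} if for every rational $\varepsilon > 0$ the divisor $D + \varepsilon A$ is $\QQ$-linearly equivalent to an effective one.
\end{definition}

This does not depend on $A$, and for $\QQ$-Cartier divisors it is the usual notion. If $(Y, D)$ is a Calabi--Yau pair then $-K_Y$ is pseudo-effective, because $-K_Y + \varepsilon A$ is the sum of $D$ and the ample divisor $\varepsilon A - (K_Y + D)$.

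\begin{lemma}[{cf. \cite[Claim 6.1]{Ko17}}]
\label{ToMFS}
Let $Y_0$ be a uniruled normal projective variety such that $-K_{Y_0}$ is pseudo-effective. Then $Y_0$ is birational to a Mori fibre space $Y \rightarrow Z$ such that $-K_Y$ is pseudo-effective.
\end{lemma}

\begin{proof}
Run the minimal model program over $Y_0$ on a resolution of $Y_0$. It gives a birational morphism $h: Y_1 \rightarrow Y_0$ such that $Y_1$ is terminal and $\QQ$-factorial and $K_{Y_1}$ is $h$-nef. Take an effective divisor $D \simq -K_{Y_0} + \varepsilon A$ and write
$$
K_{Y_1} + D_1 = h^*(K_{Y_0} + D), \qquad h_* D_1 = D.
$$
The divisor $-D_1$ is $h$-nef, so $D_1$ is effective by the negativity lemma \cite[Lemma 3.39]{KM98}. Since $D_1 \simq -K_{Y_1} + \varepsilon h^* A$ and $\varepsilon$ is arbitrary, $-K_{Y_1}$ is pseudo-effective.

By \cite[Corollary 1.3.3]{BCHM} there is a birational contraction from $Y_1$ to a Mori fibre space $Y$. The class $-K_Y$ is the push-forward of $-K_{Y_1}$, so it is pseudo-effective.
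\end{proof}

Let $K$ be a field with a discrete valuation $v$ whose residue characteristic is not $2$. A class $\alpha \in \Br K$ of order $2$ has a residue $\partial_v \alpha$ in the multiplicative group of the residue field modulo squares. The class is \textit{ramified} at $v$ if this residue is nontrivial. The conic $z^2 - aw^2 = br^2$ has the class $(a, b)$. If $v(a) = 1$ and $v(b) = 0$ then $\partial_v (a, b) = \partial_v (b, a)$ is the reduction $\overline{b}$ of $b$ (see \cite[Chapters 6 and 7]{GS06}).

\begin{lemma}
\label{Residue}
Assume that $K(\sqrt{b})$ splits $\alpha$, that $v(b) = 0$ and that $\alpha$ is ramified at $v$. Then $\partial_v \alpha = \overline{b}$ modulo squares.
\end{lemma}

\begin{proof}
The extension $K(\sqrt{b})$ is unramified at $v$, and its residue field is obtained by adjoining a square root of $\overline{b}$. Residues commute with unramified extensions, so $\partial_v \alpha$ becomes a square in this field. Hence it equals $1$ or $\overline{b}$ modulo squares.
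\end{proof}

\begin{definition}
\label{MoriCB}
Let $C$ be a smooth conic over a finitely generated extension $K$ of $\CC$. A \textit{Mori model} of $C$ is a Mori fibre space $f: Y \rightarrow Z$ with $\CC(Z) = K$ and with generic fibre $C$.
\end{definition}

Let $f: Y \rightarrow Z$ be a Mori model of $C$ and $F$ be a general fibre. The variety $Z$ is $\QQ$-factorial, and every $\QQ$-divisor $D$ on $Y$ can be written as
$$
D \simq -aK_Y + f^* M, \qquad 2a = D \cdot F.
$$
Since $Y$ is smooth in codimension $2$, there is a smooth open subset $Z^{\circ} \subset Z$ with complement of codimension at least $2$ over which $Y$ is smooth and $f$ is a flat family of plane conics. We denote by $\Delta_Z$ the closure of the discriminant divisor of this family. It contains every prime divisor along which the class of $C$ is ramified.

For $\QQ$-divisors $D_1$, $D_2$ on $Y$ we put
$$
\langle D_1, D_2 \rangle = f_*(D_1 \cdot D_2).
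$$
This is a $\QQ$-divisor class on $Z$, and it can be computed over $Z^{\circ}$.

\begin{lemma}
\label{Pairing}
The pairing has the following properties.

(i) If $D_i \simq -a_i K_Y + f^* M_i$ then
$$
\langle D_1, D_2 \rangle \simq -a_1 a_2 (4K_Z + \Delta_Z) + 2a_1 M_2 + 2a_2 M_1.
$$

(ii) If $D_1$ and $D_2$ are distinct prime divisors then $\langle D_1, D_2 \rangle$ is effective.

(iii) If a prime divisor $D$ dominates $Z$ then $\langle K_Y - f^* K_Z + D, D \rangle$ is the class of an effective divisor. This divisor contains every prime divisor of $Z$ at which the extension $\CC(D) / K$ is ramified.
\end{lemma}

\begin{proof}
We work over $Z^{\circ}$. The conic bundle is a divisor in $\Pro(\mathcal{E})$, where $\mathcal{E} = f_* \OO(-K_{Y/Z})$, and the tautological class $\xi$ restricts to $-K_{Y/Z}$. By adjunction this divisor has class $2\xi - c_1(\mathcal{E})$. Therefore $\Delta_Z \sim -c_1(\mathcal{E})$ and
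$$
\langle K_{Y/Z}, K_{Y/Z} \rangle = 2c_1(\mathcal{E}) - c_1(\mathcal{E}) \sim -\Delta_Z.
$$
Together with the projection formula $\langle D, f^* M \rangle = (D \cdot F) M$ this gives (i). Assertion (ii) holds because $D_1 \cdot D_2$ is an effective cycle.

For (iii) we shrink $Z^{\circ}$ so that $D$ is finite and flat over it. The restriction of $K_{Y/Z} + D$ to $D$ is the relative dualizing sheaf of $D \rightarrow Z$. The trace is a section of this sheaf, and the push-forward of its divisor of zeros is the discriminant of the algebra $f_* \OO_D$. The discriminant vanishes wherever $D \rightarrow Z$ is not \'etale.
\end{proof}

\section{Mori fibre spaces}

Throughout this section and the next one, $K$ is a finitely generated extension of $\CC$ of transcendence degree $m \geqslant 1$, and $C$ is a smooth conic over $K$ with class $\alpha$. We denote by $X$ a variety with function field $K(C)$.

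\begin{definition}
\label{Strong}
The conic $C$ is \textit{strongly ramified} if there are a smooth projective model $S$ of $K$ and a nonzero reduced simple normal crossing divisor $\Delta$ on $S$ such that $\alpha$ is ramified along each component of $\Delta$ and $6K_S + \Delta$ is big.
\end{definition}

The aim of this section is the following form of V.\,Sarkisov's rigidity theorem \cite{Sa82}. We include a proof, since we need it in every dimension and for arbitrary Mori fibre spaces.

\begin{proposition}
\label{Rigid}
Let $C$ be strongly ramified. Then every Mori fibre space $f: Y \rightarrow Z$ with function field $K(C)$ is a Mori model of $C$.
\end{proposition}

We first check that the positivity in Definition \ref{Strong} passes to all Mori models.

\begin{lemma}
\label{Big}
Let $C$ be strongly ramified and $Y \rightarrow Z$ be a Mori model of $C$. Then $6K_Z + \Delta_Z$ and $4K_Z + \Delta_Z$ are big.
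\end{lemma}

\begin{proof}
Take a smooth projective variety $S'$ with birational morphisms to $S$ and $Z$, and let $\Delta'$ be the proper transform of $\Delta$ on $S'$. The pair $(S, \frac{1}{6}\Delta)$ is canonical by \cite[Corollary 2.31]{KM98}. Hence $6K_{S'} + \Delta'$ is the sum of the pull-back of $6K_S + \Delta$ and an effective divisor, so it is big. Its push-forward to $Z$ is big as well. The push-forward of $\Delta'$ is contained in $\Delta_Z$, and thus $6K_Z + \Delta_Z$ is big. Finally,
$$
3(4K_Z + \Delta_Z) = 2(6K_Z + \Delta_Z) + \Delta_Z. \qedhere
$$
\end{proof}

\begin{lemma}
\label{Adjoint}
Let $C$ be strongly ramified. Let $W$ be a smooth projective model of $K(C)$ with a morphism $\pi: W \rightarrow S$, and let $F$ be a general fibre of $\pi$. If $H$ is a big base point free divisor on $W$ and $2\mu = H \cdot F$, then
$$
\kappa\left(K_W + \tfrac{1}{\mu} H\right) = m.
$$
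\end{lemma}

\begin{proof}
Take general members $H_1, \ldots, H_r$ of $|H|$, where $r \geqslant 2$ and $r\mu > 2$, and put
$$
\Theta = \frac{1}{r\mu}(H_1 + \ldots + H_r).
$$
The pair $(W, \Theta)$ is terminal, $\Theta$ is big, and $K_W + \Theta$ has degree $0$ on $F$. By \cite[Theorem 1.2 and Corollary 1.4.2]{BCHM} a $(K_W + \Theta)$-minimal model program over $S$ ends with a pair $(W_1, \Theta_1)$ such that $K_{W_1} + \Theta_1$ is semiample over $S$. Thus $K_{W_1} + \Theta_1$ is the pull-back of a $\QQ$-Cartier divisor under a contraction $W_1 \rightarrow Z_1$, where $Z_1 \rightarrow S$ is birational.

The program does not change the generic fibre, so it contracts none of the divisors $H_i$. Hence $W_1$ is terminal. Now run a $K_{W_1}$-minimal model program over $Z_1$. It ends with a Mori model $g: V \rightarrow Z'$ of $C$, and all its steps are crepant for $K_{W_1} + \Theta_1$. So there is a $\QQ$-divisor $L$ on $Z'$ such that
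$$
K_V + \Theta_V \simq g^* L, \qquad \kappa(K_W + \Theta) = \kappa(L),
$$
where $\Theta_V$ is the image of $\Theta$.

The images of $H_1$ and $H_2$ on $V$ are distinct prime divisors, each $\QQ$-linearly equivalent to $\mu(-K_V + g^* L)$. By Lemma \ref{Pairing} (i) and (ii) the class $4L - (4K_{Z'} + \Delta_{Z'})$ is effective. Therefore $L$ is big by Lemma \ref{Big}, that is, $\kappa(L) = m$.
\end{proof}

We can now deduce Proposition \ref{Rigid}.

\begin{proof}[Proof of Proposition \ref{Rigid}]
Choose a very ample divisor $H = -\nu K_Y + f^* A$, where $\nu > 0$ and $A$ is ample on $Z$. Let $p: W \rightarrow Y$ be a resolution such that the map $\pi: W \rightarrow S$ is a morphism. Let $F$ be a general fibre of $\pi$ and put $2\mu = p^* H \cdot F$. Since $Y$ is terminal, $K_W = p^* K_Y + E$ with $E$ effective and exceptional. So Lemma \ref{Adjoint} shows that the divisor
$$
K_Y + \frac{1}{\mu} H = \left(\frac{\nu}{\mu} - 1\right)(-K_Y) + \frac{1}{\mu} f^* A
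$$
has Iitaka dimension $m$. Restricting it to a general fibre of $f$ we get $\nu \geqslant \mu$.

On the other hand, $K_W + \frac{1}{\nu} p^* H = \frac{1}{\nu} p^* f^* A + E$. Intersecting with $F$ we get
$$
-2 + \frac{2\mu}{\nu} = \frac{1}{\nu}\, p^* f^* A \cdot F + E \cdot F \geqslant 0.
$$
Hence $\mu = \nu$ and $p^* f^* A \cdot F = 0$. The first equality gives $\dim Z = \kappa(f^* A) = m$, so a general fibre of $f$ is an irreducible curve. The second one says that $p(F)$ is such a fibre. Thus $f$ and $\pi$ define the same subfield of $K(C)$.
\end{proof}

\section{Geometry of double sections}

This section is devoted to the theorem below.

\begin{theorem}
\label{Criterion}
Let $C$ be strongly ramified. Assume that $X$ is birational to a normal projective variety with pseudo-effective anticanonical class. Then there are a quadratic extension $L / K$ that splits $\alpha$ and a normal projective $\QQ$-factorial model $Z$ of $K$ such that
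$$
-\left(K_Z + \tfrac{1}{2} B\right)
$$
is pseudo-effective, where $B \subset Z$ is the reduced branch divisor of $L / K$. In particular,

(i) the class $-K_Z$ is pseudo-effective;

(ii) the field $L$ is not the function field of a variety of general type.
\end{theorem}

By Lemma \ref{ToMFS} and Proposition \ref{Rigid} there is a Mori model $f: Y \rightarrow Z$ of $C$ such that $-K_Y$ is pseudo-effective. We fix it until the end of the section, together with an ample divisor $A$ on $Y$ and a general fibre $F$.

Let $\mathcal{N}$ be the set of nonzero classes $\gamma \in N_1(Z)$ which are non-negative on all effective divisors. It is nonempty. Every big divisor is positive on $\mathcal{N}$, so $\mathcal{N}$ is convex. For $\gamma \in \mathcal{N}$ we put
$$
q_{\gamma}(D_1, D_2) = \langle D_1, D_2 \rangle \cdot \gamma.
$$
By Lemma \ref{Pairing} (ii) this number is non-negative for distinct prime divisors. A prime divisor $D$ on $Y$ will be called \textit{$\gamma$-negative} if $q_{\gamma}(D, D) < 0$.

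\begin{lemma}
\label{Exists}
For every $\gamma \in \mathcal{N}$ there is a $\gamma$-negative prime divisor.
\end{lemma}

\begin{proof}
By Lemmas \ref{Pairing} (i) and \ref{Big} we have
$$
q_{\gamma}(K_Y, K_Y) = -(4K_Z + \Delta_Z) \cdot \gamma < 0.
$$
So for small $\varepsilon > 0$ an effective divisor $R \simq -K_Y + \varepsilon A$ satisfies $q_{\gamma}(R, R) < 0$. One of the components of $R$ is then $\gamma$-negative.
\end{proof}

The next lemma adapts the computation in \cite[Lemma 9]{Ko17}.

\begin{lemma}
\label{Double}
Let $D \simq -aK_Y + f^* M$ be a $\gamma$-negative prime divisor. Then $M \cdot \gamma \leqslant 0$ and $a = 1$.
\end{lemma}

\begin{proof}
If $a = 0$ then $q_{\gamma}(D, D) = 0$, so $a > 0$. Thus $D$ defines a point of degree $2a$ on $C$. Since $\alpha \ne 0$, the conic has no points of odd degree, and $a$ is a positive integer.

Consider the linear function
$$
\lambda(R) = q_{\gamma}(D, R) - \frac{q_{\gamma}(D, D)}{2a}\,(R \cdot F)
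$$
on $\QQ$-divisor classes of $Y$. We have $\lambda(D) = 0$, and both summands are non-negative if $R$ is a prime divisor different from $D$. So $\lambda$ is non-negative on effective divisors. Applying it to $-K_Y + \varepsilon A$ and letting $\varepsilon$ tend to $0$ we get $\lambda(-K_Y) \geqslant 0$. Therefore
$$
0 \leqslant a\lambda(-K_Y) = \lambda(D - f^* M) = -q_{\gamma}(D, f^* M) = -2a\, M \cdot \gamma,
$$
which is the first assertion.

By Lemma \ref{Pairing} (i) and (iii) the class
$$
\langle K_Y - f^* K_Z + D, D \rangle \simq (4a - 2) M - a\bigl((4a - 2) K_Z + (a - 1) \Delta_Z\bigr)
$$
is effective. Intersecting it with $\gamma$ we obtain
$$
\bigl((4a - 2) K_Z + (a - 1) \Delta_Z\bigr) \cdot \gamma \leqslant 0.
$$
For $a \geqslant 2$ the divisor
$$
(4a - 2) K_Z + (a - 1) \Delta_Z = \frac{2a - 1}{3}\,(6K_Z + \Delta_Z) + \frac{a - 2}{3}\,\Delta_Z
$$
is big by Lemma \ref{Big}. Hence $a = 1$.
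\end{proof}

\begin{lemma}
\label{Uniform}
There is a prime divisor which is $\gamma$-negative for all $\gamma \in \mathcal{N}$.
\end{lemma}

\begin{proof}
Suppose that two distinct prime divisors $D$ and $D'$ are $\gamma$-negative for the same $\gamma$. By Lemma \ref{Double} we can write $D \simq -K_Y + f^* M$ and $D' \simq -K_Y + f^* M'$, where $M$ and $M'$ are non-positive on $\gamma$. Then
$$
q_{\gamma}(D, D') = -(4K_Z + \Delta_Z) \cdot \gamma + 2(M + M') \cdot \gamma < 0,
$$
which is impossible.

So the open subsets $\{\gamma \in \mathcal{N} : q_{\gamma}(D, D) < 0\}$, indexed by the prime divisors $D$, are pairwise disjoint. They cover $\mathcal{N}$ by Lemma \ref{Exists}. Since $\mathcal{N}$ is connected, one of them is the whole of $\mathcal{N}$.
\end{proof}

We can now deduce Theorem \ref{Criterion}.

\begin{proof}[Proof of Theorem \ref{Criterion}]
Let $D$ be the divisor given by Lemma \ref{Uniform}. By Lemma~\ref{Double} we have $D \simq -K_Y + f^* M$, and $M \cdot \gamma \leqslant 0$ for all $\gamma \in \mathcal{N}$. The pseudo-effective cone of $Z$ equals its double dual, so $-M$ is pseudo-effective.

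The field $L = \CC(D)$ is a quadratic extension of $K$, and $C$ has a point over it. By Lemma \ref{Pairing} (i) and (iii) we have $2M - 2K_Z \simq B + B'$, where $B'$ is effective. Hence
$$
-\left(K_Z + \tfrac{1}{2} B\right) \simq -M + \tfrac{1}{2} B'
$$
is pseudo-effective. This proves the first assertion and (i).

Let $T$ be a resolution of the normalization of $Z$ in $L$, and let $H$ be the pull-back to $T$ of an ample divisor $H_Z$. By the Hurwitz formula
$$
K_T \cdot H^{m-1} = 2\left(K_Z + \tfrac{1}{2} B\right) \cdot H_Z^{m-1} \leqslant 0.
$$
Since $H$ is nef and big, $K_T$ is not big. This proves (ii).
\end{proof}

\begin{remark}
\label{NoDegree}
Theorem \ref{Criterion} gives no control over the model $Z$. Therefore it is not enough for us to exclude double sections whose branch divisor has small degree on one fixed model. For instance, a double plane branched along a curve of degree $2d$ with an ordinary point of multiplicity $2d - 2$ is rational for every $d \geqslant 2$.
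\end{remark}

\section{Double covers of $\Pro^1 \times \Pro^1$}

This section contains the proof of Theorem \ref{Bisections}. Let $S = \Pro^1 \times \Pro^1$ with affine coordinates $s$ and $t$. Let $L$ be a quadratic extension of $\CC(s, t)$ and $B \subset S$ be its reduced branch curve. Denote by $2l_1$ the intersection number of $B$ with a line $t = \mathrm{const}$, and by $2l_2$ the intersection number with a line $s = \mathrm{const}$. Put $l = l_1 + l_2$.

Let $T$ be a smooth projective model of $L$. The number $\chi = \chi(\OO_T)$ does not depend on its choice. We begin with two estimates for $\chi$ which hold for any singularities of $B$.

\begin{lemma}
\label{Lower}
We have $8\chi \geqslant 16 - 4l - e(B)$.
\end{lemma}

\begin{proof}
We use the canonical resolution (see \cite[III.7 and V.22]{BHPV}). Put $S_0 = S$ and $B_0 = B$. If $B_{i-1}$ has a singular point, of multiplicity $m_i \geqslant 2$, let $\sigma_i: S_i \rightarrow S_{i-1}$ be its blowup with exceptional curve $E_i$, and put
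$$
k_i = \left\lfloor \frac{m_i}{2} \right\rfloor, \qquad B_i = \sigma_i^* B_{i-1} - 2k_i E_i.
$$
The normalization $T_i$ of $S_i$ in $L$ is branched exactly along the reduced curve $B_i$. After finitely many steps $B_i$ becomes smooth, and we take for $T$ the last surface $T_i$. Its invariants are
$$
K_T^2 = 4(l_1 - 2)(l_2 - 2) - 2\sum (k_i - 1)^2,
$$
$$
\chi = 1 + (l_1 - 1)(l_2 - 1) - \frac{1}{2}\sum k_i (k_i - 1).
$$
Hence $K_T^2 - 4\chi = 8 - 4l + 2\sum (k_i - 1)$, and Noether's formula gives
$$
e(T) = 12\chi - K_T^2 = 8\chi + 4l - 8 - 2\sum (k_i - 1).
$$

Now we estimate $e(T)$ step by step. We have $e(T_i) = 2e(S_i) - e(B_i)$ and
$$
e(S_i) = e(S_{i-1}) + 1, \qquad e(B_i) = e(B_{i-1}) - 1 + e(B_i \cap E_i).
$$
If $m_i$ is even then $B_i \cap E_i$ consists of at most $2k_i$ points. If $m_i$ is odd then $B_i \cap E_i = E_i$. In both cases $e(B_i \cap E_i) \leqslant 2k_i$, so
$$
e(T_i) - e(T_{i-1}) \geqslant 3 - 2k_i > -2(k_i - 1).
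$$
Since $e(T_0) = 8 - e(B)$, we get
$$
e(T) \geqslant 8 - e(B) - 2\sum (k_i - 1).
$$
Comparing this with the formula for $e(T)$ proves the lemma.
\end{proof}

\begin{lemma}
\label{Upper}
If $l \geqslant 3$ and $T$ is not of general type then $\chi \leqslant l - 2$.
\end{lemma}

\begin{proof}
We may assume that $T \rightarrow S$ is a morphism. The pull-back $H$ of $\OO(1, 1)$ is big and base point free, and $K_T \cdot H = 2(l - 4)$ by the Hurwitz formula.

If $\kappa(K_T) = -\infty$ then $\chi \leqslant 1 \leqslant l - 2$. Otherwise $K_T \cdot H \geqslant 0$, so $l \geqslant 4$ and we may assume that $\chi > 2$. This excludes Kodaira dimension $0$. Therefore $T$ has an elliptic fibration with a general fibre $\Phi$. By the canonical bundle formula \cite[V.12]{BHPV} the class $K_T - (\chi - 2)\Phi$ is numerically equivalent to an effective divisor. Moreover $H \cdot \Phi \geqslant 2$, because $\Phi$ is not rational and $H$ is big and base point free. Thus $2(\chi - 2) \leqslant 2(l - 4)$.
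\end{proof}

From now on $\alpha$ is a class as in Theorem \ref{Bisections} and $L$ splits $\alpha$. Let $\Lambda_i$ be the line $s = a_i$ and $\Lambda'_j$ be the line $t = b_j$.

\begin{lemma}
\label{OddPoints}
If $\Lambda_i \not\subset B$ then $B$ meets $\Lambda_i$ with odd multiplicity exactly at the points $(a_i, -a_i)$ and $(a_i, \infty)$. If $\Lambda'_j \not\subset B$ then $B$ meets $\Lambda'_j$ with odd multiplicity exactly at the points $(b_j, b_j)$ and $(\infty, b_j)$.
\end{lemma}

\begin{proof}
If $\Lambda_i \not\subset B$ then we can write $L = \CC(s, t)(\sqrt{b})$, where $b$ is a unit along $\Lambda_i$. The divisor of $b$ is congruent to $B$ modulo $2$. By Lemma \ref{Residue} the restriction of $b$ to $\Lambda_i$ equals $t + a_i$ modulo squares. The lines $\Lambda'_j$ are treated in the same way.
\end{proof}

\begin{lemma}
\label{Bidegree}
We have $l_1 \geqslant 1$, $l_2 \geqslant 1$ and $l \geqslant 3$.
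\end{lemma}

\begin{proof}
Suppose that $l_2 = 0$. Then $B$ is a union of lines $s = \mathrm{const}$, and by Lemma \ref{OddPoints} it contains all the lines $\Lambda_i$. So $B$ meets $\Lambda'_1$ transversally in at least $N$ points, contrary to the same lemma. The case $l_1 = 0$ is symmetric.

Suppose that $l_1 = l_2 = 1$, so that $B$ has bidegree $(2, 2)$. At most two of the lines $\Lambda_i$ lie in $B$. By Lemma \ref{OddPoints} the curve $B$ has at least $N - 2 > 4$ common points with each of the curves $s + t = 0$ and $t = \infty$. Hence it contains both of them. In the same way it contains the curves $s - t = 0$ and $s = \infty$. The union of these four curves has bidegree $(3, 3)$, which is a contradiction.
\end{proof}

\begin{lemma}
\label{Euler}
We have $e(B) \leqslant 2l - \frac{N}{2}(l - 2)$.
\end{lemma}

\begin{proof}
Let $B_c$ be the intersection of $B$ with the line $s = c$. For all but finitely many $c$ it consists of $2l_2$ points, so
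$$
e(B) = 4l_2 - \sum_{c \in \Pro^1} \bigl(2l_2 - e(B_c)\bigr).
$$
Each set $B_c$ either has at most $2l_2$ points or is a line. Since $l_2 \geqslant 1$, all the summands are non-negative.

If $\Lambda_i \subset B$ then $e(B_{a_i}) = 2 \leqslant l_2 + 1$. Otherwise, by Lemma \ref{OddPoints}, all points of $B_{a_i}$ except two have even multiplicity, and again $e(B_{a_i}) \leqslant l_2 + 1$. Therefore
$$
e(B) \leqslant 4l_2 - N(l_2 - 1).
$$
The other projection gives $e(B) \leqslant 4l_1 - N(l_1 - 1)$. The required inequality is the average of these two.
\end{proof}

We can now deduce Theorem \ref{Bisections}.

\begin{proof}[Proof of Theorem \ref{Bisections}]
By Lemmas \ref{Lower} and \ref{Euler} we have
$$
8\chi \geqslant 16 - 6l + \frac{N}{2}(l - 2) = 4 + \left(\frac{N}{2} - 6\right)(l - 2).
$$
Here $l \geqslant 3$ by Lemma \ref{Bidegree} and $N \geqslant 28$, so $\chi > l - 2$. By Lemma \ref{Upper} the surface $T$ is of general type.
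\end{proof}

\section{Examples}

It remains to find strongly ramified conics which are split by a rational field, although no quadratic splitting field satisfies the conclusion of Theorem \ref{Criterion}. In dimensions $2$ and $3$ we use the same equation.

\begin{example}
\label{Key}
Let $K$ be a field of characteristic different from $2$. Take nonzero elements $x$, $y$, $P$, $Q$ of $K$ such that $P + Q$ and $xQ + yP$ are also nonzero. Let $C$ be the conic
$$
z^2 + PQ\,w^2 = (P + Q)(xQ + yP)\,r^2.
$$
Its class is $\alpha = \bigl(-PQ, (P + Q)(xQ + yP)\bigr)$.
\end{example}

\begin{lemma}
\label{KeyLemma}
The conic of Example \ref{Key} has the following properties, where $v$ is a discrete valuation of $K$ with residue characteristic different from $2$.

(i) It has a point over $K(\sqrt{x}, \sqrt{y})$.

(ii) If $v(P) = 1$ and $v(Q) = v(x) = v(y) = 0$ then $\partial_v \alpha = \overline{x}$.

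(iii) If $v(Q) = 1$ and $v(P) = v(x) = v(y) = 0$ then $\partial_v \alpha = \overline{y}$.
\end{lemma}

\begin{proof}
Assertion (i) follows from the identity
$$
\bigl(\sqrt{x}\,Q + \sqrt{y}\,P\bigr)^2 + PQ\bigl(\sqrt{x} - \sqrt{y}\bigr)^2 = (P + Q)(xQ + yP).
$$
In case (ii) the element $(P + Q)(xQ + yP)$ has the same reduction as $xQ^2$. In case (iii) it has the same reduction as $yP^2$.
\end{proof}

We are ready to establish Theorem \ref{Main}.

\begin{proof}[Proof of Theorem \ref{Main}]
Put $x = s + t$ and $y = s - t$. We construct by induction geometrically integral varieties $X_n$ over $\QQ$, for $n \geqslant 3$, such that:

\begin{enumerate}

\item the field $\QQ(X_n)$ is a regular extension of $\QQ(s, t)$;

\item the field $\QQ(X_n)(\sqrt{x}, \sqrt{y})$ is purely transcendental over $\QQ$;

\item the variety $(X_n)_{\CC}$ is not birational to a normal projective variety with pseudo-effective anticanonical class.

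\end{enumerate}

\noindent By (1) the extension in (2) is Galois with group $\CG_2^2$, so these properties imply the theorem.

Let $n = 3$. Take polynomials $P \in \QQ[s]$ and $Q \in \QQ[t]$ of degree $28$ with simple roots $a_i$ and $b_j$ respectively. Let $C$ be the conic of Example \ref{Key} over $\QQ(s, t)$, and let $X_3$ be a variety whose function field is that of $C$. Property (1) is clear. The field $\QQ(s, t)(\sqrt{x}, \sqrt{y}) = \QQ(\sqrt{x}, \sqrt{y})$ is purely transcendental, and $C$ has a point over it by Lemma \ref{KeyLemma} (i). This gives (2).

Now extend the ground field to $\CC$. By Lemma \ref{KeyLemma} the class $\alpha$ has residue $t + a_i$ along the line $s = a_i$ and residue $s - b_j$ along the line $t = b_j$. These residues are nontrivial. The sum $\Delta$ of these lines is a simple normal crossing divisor on $S = \Pro^1 \times \Pro^1$, and $6K_S + \Delta$ has bidegree $(16, 16)$. So $C$ is strongly ramified. If (3) failed, then by Theorem \ref{Criterion} (ii) the class $\alpha$ would have a quadratic splitting field which is not of general type. This contradicts Theorem \ref{Bisections}.

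Assume that $X_n$ is constructed, and let $S$ be a smooth projective model of $X_n$ over $\QQ$. Take a very ample divisor $H$ such that $6K_S + H$ is big, and two general members $\Delta$ and $\Delta'$ of $|H|$ defined over $\QQ$. Let $h$ be a function with divisor $\Delta - \Delta'$, and let $C$ be the conic
$$
z^2 - xw^2 = hr^2
$$
over $\QQ(S)$. Let $X_{n+1}$ be a variety whose function field is that of $C$. Property (1) is clear, and (2) holds because $C$ has a point over $\QQ(S)(\sqrt{x})$.

By (1) the function $x$ is not a square in $\CC(S)$. The normalization of $S_{\CC}$ in $\CC(S)(\sqrt{x})$ is finite over $S_{\CC}$, so the preimage of $\Delta_{\CC}$ in it is reduced and irreducible by Bertini's theorem. This means that the restriction of $x$ to $\Delta_{\CC}$ is not a square. Hence the class $(x, h)$ is ramified along the smooth divisor $\Delta_{\CC}$, and $C$ is strongly ramified over $\CC(S)$. If (3) failed for $X_{n+1}$, then by Theorem \ref{Criterion} (i) it would fail for $X_n$.
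\end{proof}

\begin{proof}[Proof of Corollary \ref{Cremona}]
Let $X$ be the variety of Theorem \ref{Main}. Then $\CC(X)$ is the field of invariants of a subgroup $G \cong \CG_2^2$ of $\Bir \Pro^n_{\CC}$. Suppose that $G$ is regularized on a normal projective variety $\widetilde{Y}$ with pseudo-effective $-K_{\widetilde{Y}}$. The quotient $Y = \widetilde{Y} / G$ is a normal projective variety birational to $X_{\CC}$.

Let $q: \widetilde{Y} \rightarrow Y$ be the quotient map and $A$ be an ample divisor on $Y$. We have $K_{\widetilde{Y}} = q^* K_Y + R$ with $R$ effective. For every rational $\varepsilon > 0$ there is an effective divisor $D \simq -K_{\widetilde{Y}} + \varepsilon q^* A$, and then
$$
4(-K_Y + \varepsilon A) \simq q_*(D + R).
$$
So $-K_Y$ is pseudo-effective, contrary to Theorem \ref{Main}.
\end{proof}

For surfaces over a non-closed field the role of Theorem \ref{Criterion} is played by the following result.

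\begin{theorem}[{\cite[Corollary 11]{Ko17}}]
\label{KollarSurface}
Let $\ka$ be a field of characteristic different from $2$. Let $X \rightarrow \Pro^1_{\ka}$ be a smooth relatively minimal conic bundle with more than $12$ singular geometric fibres. If $X$ is birational over $\ka$ to a normal projective surface with pseudo-effective anticanonical class, then $X$ has a double section whose normalization has genus at most $1$.
\end{theorem}

The function field of such a double section is $\ka(t)(\sqrt{b})$, where $b$ is a square-free polynomial of degree at most $4$. Here $b$ is constant if the double section is a pair of conjugate sections.

Finally, we establish Theorem \ref{Surfaces}.

\begin{proof}[Proof of Theorem \ref{Surfaces}]
We apply Example \ref{Key} with $K = \ka(t)$, $x = t$ and $y = t + 2$. We will choose coprime square-free polynomials $P$ and $Q$ such that:

\begin{itemize}

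\item $PQ$ is coprime to $xy$ and $\deg PQ \geqslant 13$;

\item $x$ is not a square modulo any irreducible factor of $P$;

\item $y$ is not a square modulo any irreducible factor of $Q$.

\end{itemize}

\noindent Then $P + Q$ and $xQ + yP$ are nonzero, as one sees by reducing modulo a factor of $PQ$. Let $X \rightarrow \Pro^1_{\ka}$ be a smooth relatively minimal conic bundle with generic fibre $C$.

The field $K(\sqrt{x}, \sqrt{y})$ has degree $4$ over $K$. It is generated over $\ka$ by $\sqrt{y} + \sqrt{x}$, because $(\sqrt{y} + \sqrt{x})(\sqrt{y} - \sqrt{x}) = 2$. By Lemma \ref{KeyLemma} (i) the surface $X$ is birational to a quotient of a $\ka$-rational surface by $\CG_2^2$. By Lemma \ref{KeyLemma} (ii) and (iii) it has at least $13$ singular geometric fibres. In view of Theorem \ref{KollarSurface}, it is enough to choose $P$ and $Q$ so that $K(\sqrt{b})$ does not split $\alpha$ for any nonzero polynomial $b$ of degree at most $4$.

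Let $\ka = \QQ$. Put
$$
P = \prod_{i=1}^{7} (t - 17i), \qquad Q = \prod_{j=8}^{14} (t - 17j).
$$
The residues are the numbers $17i$ and the numbers $17j + 2$, that is, $138$, $155$, $172$, $189$, $206$, $223$ and $240$. None of them is a square, so the three conditions hold.

Suppose that $K(\sqrt{b})$ splits $\alpha$ and $\deg b \leqslant 4$. Write $b(17t) = 17^d\, b_0(t)$, where $b_0$ has $17$-integral coefficients and a nonzero reduction modulo $17$. This reduction has at most $4$ roots. So there are $i \in \{1, \ldots, 7\}$ and $j \in \{8, \ldots, 14\}$ such that both $b(17i)$ and $b(17j)$ have $17$-adic valuation $d$. By Lemma \ref{Residue} these numbers equal $17i$ and $17j + 2$ modulo squares. Thus $d$ is both odd and even, which is a contradiction.

Let $\ka$ be finite. There are only finitely many nonzero polynomials $b$ of degree at most $4$. For each of them $K(\sqrt{x}, \sqrt{y})$ is not contained in $K(\sqrt{b})$. Hence some automorphism of $K(\sqrt{b}, \sqrt{x}, \sqrt{y})$ over $K$ fixes $\sqrt{b}$ and moves $\sqrt{x}$ or $\sqrt{y}$. By Chebotarev's theorem there are infinitely many monic irreducible polynomials coprime to $bxy$ modulo which $b$ is a square and at least one of $x$, $y$ is not.

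Take a finite set of such irreducible polynomials, of total degree at least $13$, which contains at least one for each $b$. Let $P$ be the product of those modulo which $x$ is not a square, and $Q$ be the product of the others. The three conditions hold. For each $b$ the class $\alpha$ is ramified at a place where $b$ reduces to a nonzero square. By Lemma \ref{Residue} the field $K(\sqrt{b})$ does not split $\alpha$.
\end{proof}

\end{document}
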